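\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\providecommand{\ip}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Dispersive SQG and the inviscid Boussinesq system]{Global solutions of the dispersive SQG equation and the sharp stability time for the inviscid Boussinesq system}
\author{Claude}
\date{Autonomous unpublished manuscript}
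\subjclass[2020]{35Q35, 35Q86, 35B35, 76B55, 76B70}
\keywords{dispersive surface quasi-geostrophic equation, inviscid Boussinesq system, global existence, parametric instability}

\begin{abstract}
We prove that small, smooth and localized solutions of the inviscid dispersive SQG equation on $\R^2$ are global and scatter. For data of size $\eps$ the longest known lifespan was $\eps^{-2}$. The inviscid Boussinesq system near a linear stable stratification has the same linear semigroup, but we show that it behaves differently. Its perturbations of size $\eps$ exist and remain small for times of order $\eps^{-2}\abs{\log\eps}^2$, and some of them reach size one in a Sobolev norm on this same timescale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns two quadratic perturbations of the equation
\[
 \partial_t\theta=R_1\theta,\qquad \theta:\R^+\times\R^2\to\R,
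\]
where $R_1$ is the Riesz transform with symbol $-i\xi_1/\abs\xi$. Elgindi and Widmayer \cite{EW} showed that its solutions decay at the sharp rate $t^{-1/2}$. They deduced that solutions of size $\eps$ of the dispersive surface quasi-geostrophic (SQG) equation and of the stratified Boussinesq system exist for a time $\eps^{-4/3}$. Jurja and Widmayer \cite{JW} extended this to $\eps^{-2}$, the time at which $\int\eps t^{-1/2}dt$ becomes of order one, and left the later behavior as an open problem. We show that beyond this time the two models behave in opposite ways.

\subsection{The SQG Equation}
The dispersive SQG equation
\begin{equation}\label{eq:sqg}
 \partial_t\theta+u\cdot\nabla\theta=R_1\theta,\qquad u=\nabla^\perp\abs\nabla^{-1}\theta,
\end{equation}
is a model for the interaction of waves and turbulence \cite{SS}. Global results are known when dissipation is added \cite{KN,CMX}. Without dissipation, the lifespan $\eps^{-4/3}$ of \cite{EW} was later obtained under weaker hypotheses in \cite{Wan,JK}, and the lifespan $\eps^{-2}$ of \cite{JW} holds for very regular, localized data. The related $\beta$-plane equation, whose waves decay like $t^{-1}$, has global small solutions \cite{PW}.

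We prove that \emph{small, smooth and localized solutions of \eqref{eq:sqg} are global, decay like $t^{-1/2}$ and scatter} (Theorem \ref{thm:sqg}). The data are measured in a space $X^N$ defined by translations, dilations and rotations, which contains the Schwartz class.

The slow decay comes from nearly horizontal frequencies. These waves oscillate in time with frequency close to $\pm1$, and they concentrate near the vertical axis. We remove their nonresonant interactions by a normal form that is a \emph{polynomial} in Riesz transforms. In the remaining interactions another wave crosses the vertical axis transversally, and local smoothing applies. As a result the energy changes only by a factor close to one on each dyadic time interval.

The combination of the scaling vector field, fractional angular regularity and localization in $\abs{\xi_2}/\abs\xi$ is taken from \cite{GPW,JW}, where the null structure of the nonlinearity is also used. Normal forms go back to \cite{Sh}; see \cite{HITW} for their use in energy estimates and \cite{DMX} for another factorized normal form in a related model. Local smoothing is used in the form of \cite{KPV}, and functions of bounded $2$-variation as in \cite{HHK}.

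\subsection{The Inviscid Boussinesq System}
Perturbations of the fluid at rest with density $-x_2$ satisfy
\begin{equation}\label{eq:bouss}
\begin{cases}
 \partial_t\omega+u\cdot\nabla\omega=\partial_1\rho,\\
 \partial_t\rho+u\cdot\nabla\rho=u_2,\\
 u=\nabla^\perp(-\Delta)^{-1}\omega.
\end{cases}
\end{equation}
The known lifespans are the same as for \eqref{eq:sqg}, see \cite{EW,Wan,JK,JW}. At the critical regularity $H^2$ the system is ill-posed \cite{BMZ}.

Here global stability is false, even for very smooth and localized data. We prove that \emph{the largest $H^N$ norm reached by time $t$ from data of size $\eps$ in $X^N$ lies between $c\eps e^{c\eps\sqrt t}$ and $C\eps e^{C\eps\sqrt t}$} (Theorem \ref{thm:bouss}, where the range of $t$ is specified). Thus $\eps^{-2}$ is the optimal time for bounds of size $O(\eps)$, the optimal time for remaining small is $\eps^{-2}\abs{\log\eps}^2$, and the rest state is nonlinearly unstable.

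The mechanism is the parametric subharmonic instability, well known in the physics of internal waves \cite{DJOV}. For plane waves it was studied rigorously in \cite{BMP} and, with viscosity, in \cite{BFM}. In our case the driving wave is the $t^{-1/2}$ tail of a localized solution, and we detect the instability by the short wave method of \cite{FV,LH}.

\subsection{Plan of the Article}
Section \ref{sec:disp} contains the linear estimates. Section \ref{sec:sqg} proves global existence for \eqref{eq:sqg}, and Section \ref{sec:bouss} treats \eqref{eq:bouss}.

\subsubsection*{Notation}
Let $\Lambda(\xi)=\xi_1/\abs\xi$, $S=x\cdot\nabla$, $\Omega=x^\perp\cdot\nabla$ and
\[
 \norm g_{X^k}^2=\sum_{\abs\alpha\le k}\norm{\partial_1^{\alpha_1}\partial_2^{\alpha_2}S^{\alpha_3}\Omega^{\alpha_4}g}_{L^2}^2 .
\]
The letters $M,M'$ denote polynomials in $R_1,R_2$ of bounded degree and coefficients, which may change from term to term. We use Calder\'on's commutator estimate \cite{Cal}
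\begin{equation}\label{eq:cald}
 \norm{[M,u\cdot\nabla]g}_{L^2}\lesssim\norm{\nabla u}_{L^\infty}\norm g_{L^2}.
\end{equation}

Throughout, $T\ge1$ is dyadic. Time norms are taken over $I_T=\{t:T\le1+t\le2T\}$, intersected with the time interval under consideration. We write $\norm F_{\bar L^qY}=T^{-1/q}\norm F_{L^q(I_T;Y)}$, and $A\lessapprox B$ means $A\lesssim B\log^C(2+T)$. For right-continuous $g:I_T\to H$ let
\[
 \Var(g;H)^2=\sup_{t_0<\dots<t_m}\sum_i\norm{g(t_i)-g(t_{i-1})}_H^2,\qquad
 \norm g_{V(H)}=\sup_t\norm{g(t)}_H+\Var(g;H).
\]

\section{Dispersion}\label{sec:disp}

Write $\xi=\abs\xi e_\vartheta$ with $e_\vartheta=(\cos\vartheta,\sin\vartheta)$, and let $p_0$ be the smallest dyadic number with $p_0\ge T^{-1/2}$. We use a partition of unity $\sum P_{\lambda,p}=1$, indexed by dyadic $\lambda>0$ and $p_0\le p\le1$, with symbols $\varphi(\abs\xi/\lambda)\chi_p(\vartheta)$. Here $\varphi$ is smooth and supported in $[1/2,2]$, and $\abs{\chi_p^{(j)}}\lesssim_jp^{-j}$. The function $\chi_p$ is supported in $p/2\le\abs{\sin\vartheta}\le2p$ if $p>p_0$, and in $\abs{\sin\vartheta}\le2p_0$ if $p=p_0$.

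The estimates below hold for all multipliers with these properties, which we call \emph{admissible}. This class is preserved by multiplication by $M$, $R_2/p$, $\partial_j/\lambda$ and $(\abs\nabla/\lambda)^{\pm1}$, and by commutation with $S$. By the reflection $x\mapsto-x$, all estimates also hold for $e^{-tR_1}$.

\subsection{Space-Time Estimates}
The horizontal group velocity is $\partial_{\xi_1}\Lambda=\xi_2^2/\abs\xi^3$. We call a multiplier $m$ \emph{$\nu$-transversal} if $\abs{m}^2\le\min(1,\nu\xi_2^2/\abs\xi^3)$.

\begin{lemm}\label{lem:st}
Let $v=e^{tR_1}g(t)$ with $\norm g_{V(L^2)}\le1$. Let $2<\tilde q<\infty$, $L>0$, and let $m$ be $\nu$-transversal. Then
\begin{align}
 \norm{P_{\lambda,p}v}_{L^{\tilde q}L^\infty}&\lesssim\lambda p^{1/2-2/\tilde q},\label{eq:str}\\
 \norm{\ip{x_1/L}^{-1/2}m(D)v}_{\bar L^{\tilde q}L^2}&\lesssim(\nu L/T)^{1/\tilde q}.\label{eq:ls}
\end{align}
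Moreover, the quantity $\norm F_*:=\Var\big(\int^te^{-t'R_1}F(t')\,dt';L^2\big)$ satisfies
\begin{align}
 \norm F_*&\le T\norm F_{\bar L^2L^2},\qquad \norm{P_{\le\mu}F}_*\lessapprox\mu T^{3/4}\norm F_{\bar L^2L^1},\label{eq:dual1}\\
 \norm{m(D)F}_*&\lesssim(\nu LT)^{1/2}\norm F_{\bar L^2L^2}\quad\text{if $F$ is supported in }\abs{x_1}\le L.\label{eq:dual2}
\end{align}
\end{lemm}

\begin{proof}
Suppose first that $g$ is constant. The kernel of $P_{1,p}P_{1,p}^*e^{tR_1}$ is
\[
 \int e^{-it\cos\vartheta}\abs{\chi_p(\vartheta)}^2G(x\cdot e_\vartheta)\,d\vartheta
\]
with $G$ a Schwartz function, so it is $O(p)$. For $p>p_0$ it is also $O(1/p\abs t)$, by one integration by parts and $\int\abs x\abs{G'(x\cdot e_\vartheta)}d\vartheta\lesssim1$. Hence it is $O(p\ip{p^2t}^{-1})$ for all $p$ and $\abs t\le T$. The $TT^*$ argument, Young's inequality and scaling give \eqref{eq:str}.

For fixed $\xi_2\ne0$ the map $\xi_1\mapsto\Lambda(\xi)$ is injective. Plancherel's theorem in $(t,x_2)$ therefore gives
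\begin{equation}\label{eq:kato}
 \sup_{x_1}\norm{m(D)e^{tR_1}g}_{L^2_{t,x_2}}\lesssim\nu^{1/2}\norm g_{L^2}.
\end{equation}
Interpolating with the $L^\infty L^2$ bound, the $L^{\tilde q}L^2$ norm over $\abs{x_1}\le2^jL$ is $O((2^j\nu L)^{1/\tilde q})$. Summing with the weights $2^{-j/2}$ gives \eqref{eq:ls}.

For general $g$, stop each time $g$ has moved by more than $2^{-k}$. This gives a step function with at most $1+4^k$ steps that lies within $2^{-k}$ of $g$. Telescoping, $g=\sum_{k\ge0}g^k$, where $g^k$ has $O(4^k)$ steps and size $O(2^{-k})$. Both estimates follow, since $\sum4^{k/\tilde q}2^{-k}<\infty$.

The first bound in \eqref{eq:dual1} is immediate. For the other two, apply the duals of \eqref{eq:str} (with $\tilde q=4$) and of \eqref{eq:kato} on each interval of a partition, and sum the squares.
\end{proof}

\subsection{Dispersive Estimate}
Fix $s=0.51$ and $q=2.01$, and put
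\[
 \norm g_\cH=\sum_{j\le4}\norm{\ip\Omega^sS^jg}_{H^{10}},\qquad c_\lambda=\ip\lambda^{-10}.
\]

\begin{prop}\label{prop:disp}
Let $v=e^{tR_1}g(t)$ with $\norm g_{V(\cH)}\le1$. Then for $t\in I_T$ and $r>0$
\begin{align}
 \textstyle\sum_p\norm{P_{\lambda,p}v(t)}_{L^\infty}&\lesssim c_\lambda\lambda T^{-1/2},\label{eq:a}\\
 \norm{P_{\lambda,p}v(t)}_{L^2(\abs x\le r)}&\lesssim c_\lambda(\lambda r/T)^{1/2},\label{eq:b}\\
 \abs{x_1}\abs{P_{\lambda,p}v(t,x)}&\lesssim c_\lambda p,\label{eq:c}\\
 \norm{P_{\lambda,p}v}_{\bar L^qL^\infty}&\lesssim c_\lambda\lambda(Tp)^{-1}.\label{eq:d}
\end{align}
Furthermore,
\begin{equation}\label{eq:e}
\begin{gathered}
 \norm{Mv}_{L^\infty W^{8,\infty}}\lesssim T^{-1/2},\qquad \norm{R_2Mv}_{L^1W^{1,\infty}}\lessapprox1,\\
 \norm{R_2^2Mv}_{L^1W^{1,\infty}}\lesssim1,\qquad \norm{(\abs\nabla R_2^2v)(\cdot,0)}_{L^1(I_T)}\lesssim T^{-1/500}.
\end{gathered}
\end{equation}
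\end{prop}

\begin{proof}
\emph{1. A pointwise bound.} By scaling we take $\lambda=1$ and drop $c_\lambda$. For dyadic $\ell\ge1$ let $g_\ell$ consist of the angular Fourier modes $k$ of $g$ with $\ell\le1+\abs k<2\ell$, and let $v_\ell=e^{tR_1}g_\ell$. Up to a constant,
\[
 P_{1,p}v_\ell=\int e^{-it\cos\vartheta}\chi_p(\vartheta)G_\ell(x\cdot e_\vartheta,\vartheta)\,d\vartheta,\qquad
 G_\ell(y,\vartheta)=\int e^{iy\varrho}\varphi(\varrho)\hat g_\ell(\varrho e_\vartheta)\varrho\,d\varrho .
\]
Integrate by parts four times in $\varrho$ and use Bernstein's inequality on the circle. For $i,k$ up to any fixed order this gives
\[
 \abs{\partial_y^i\partial_\vartheta^kG_\ell}\lesssim\ell^k\ip y^{-4}h_\ell(\vartheta),\qquad
 \norm{h_\ell}_{L^2}\lesssim\ell^{-s},\quad\norm{h_\ell}_{L^\infty}\lesssim\ell^{1/2-s}.
\]
Set
\[
 d=\frac p{1+p\abs x},\qquad W=\Big\langle\frac{x_1}{1+p\abs x}\Big\rangle^{-2}.
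\]
On the support of $\chi_p$ we have $\abs{x\cdot e_\vartheta}\gtrsim\abs{x_1}$ whenever $\abs{x_1}\gg1+p\abs x$, and so $\ip{x\cdot e_\vartheta}^{-2}\lesssim W$. The integral of $\ip{x\cdot e_\vartheta}^{-2}$ over this support is $O(d)$. For $p>p_0$, each integration by parts in $\vartheta$ gives a factor $(\ell+d^{-1})/Tp$. For $p=p_0$ this factor is $\gtrsim1$. Thus for every fixed $j\ge0$
\begin{equation}\label{eq:pw}
 \abs{P_{1,p}v_\ell}\lesssim_jW\min\Big(1,\frac{\ell+d^{-1}}{Tp}\Big)^j\min\big(d\ell^{1/2-s},d^{1/2}\ell^{-s}\big).
\end{equation}

\emph{2. Fixed time estimates.} Taking $j=0$ gives $\abs{P_{1,p}v}\lesssim Wd$, which implies \eqref{eq:c}. Taking $j=1$ and summing separately over $\ell\le1/d$ and $\ell>1/d$ gives
\[
 \abs{P_{1,p}v}\lesssim W\Big[\min\Big(d,\frac1{Tp}\Big)+d^{1/2}(Tp)^{-s}\Big]\lesssim WT^{-1/2}(1+p\abs x)^{-1/2}.
\]
The middle expression sums over $p\ge T^{-1/2}$ to $O(T^{-1/2})$, which is \eqref{eq:a}. The square of the last expression has integral $O(r/T)$ over $\abs x\sim r$, as one sees by integrating first in $x_1$. This gives \eqref{eq:b}.

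\emph{3. Averaged estimates.} Let $\ell_0=(Tp)^{0.995}$. The pieces with $\ell\le\ell_0$ contribute $O(1/Tp)$ pointwise: use \eqref{eq:pw} with $j=1$ if $\ell\le1/d$, and with $j=200$ otherwise. For the rest we use \eqref{eq:str}. Since $0.995s\ge1-\frac1q+\frac1{250}$ and $Tp\ge T^{1/2}$,
\begin{equation}\label{eq:rough}
 \norm{P_{1,p}v_{>\ell_0}}_{\bar L^qL^\infty}\lesssim T^{-1/q}p^{1/2-2/q}\ell_0^{-s}\le(Tp)^{-1}T^{-1/500}.
\end{equation}
This proves \eqref{eq:d}. Each factor $R_2$ gains a factor $p$, so summation gives the first three bounds in \eqref{eq:e}.

For the last bound, the angles $p<T^{-1/4}$ contribute $O(T^{-1/4})$ by \eqref{eq:d}. If $p\ge T^{-1/4}$, $x=0$ and $\ell\le\ell_0$, then $(\ell+d^{-1})/Tp\lesssim T^{-1/400}$, and \eqref{eq:pw} with $j=800$ gives $O(T^{-2})$. The pieces with $\ell>\ell_0$ are covered by \eqref{eq:rough}.
\end{proof}

\section{Global Solutions of the SQG Equation}\label{sec:sqg}

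Fix an integer $N\ge10^5$ and put $n=\lfloor N/2\rfloor+1$. Let $\theta$ solve \eqref{eq:sqg} with $\norm{\theta_0}_{X^N}\le\eps$. We write
\[
 \cN(g,h)=\nabla^\perp\abs\nabla^{-1}g\cdot\nabla h,\qquad
 \cL_0=\partial_t-R_1,\qquad\cL=\cL_0+u\cdot\nabla,\qquad f=e^{-tR_1}\theta .
\]
Our bounds depend only on the $X^N$ norm of the data, so by density we may assume that $\theta_0\in X^k$ for all $k$. By the standard local theory the solution then exists and stays in these spaces as long as $\nabla u$ and $\nabla\theta$ are bounded. (The fields $S$ and $\Omega$ are treated by difference quotients along dilations and rotations.)

On $I_T$ we use
\[
 Z^\alpha=\partial_1^{\alpha_1}\partial_2^{\alpha_2}S^{\alpha_3}(\Omega/T)^{\alpha_4},\qquad
 \norm g_{k,T}^2=\sum_{\abs\alpha\le k}\norm{Z^\alpha g}_{L^2}^2 .
\]
These norms are nonincreasing in $T$. Integration by parts gives $\norm g_{k,T}^2\lesssim\norm g_{k-1,T}\norm g_{k+1,T}$, so they interpolate uniformly in $T$.

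The fields $\partial_j$ and $\Omega$ obey the Leibniz rule for $\cN$, and $S$ does so up to the term $-\cN$. Hence
\begin{equation}\label{eq:leib}
 Z^\alpha\cN(g,h)=\sum_{\beta+\gamma\le\alpha,\ \beta_2+\gamma_2=\alpha_2}c_{\beta\gamma}\cN(Z^\beta g,Z^\gamma h),\qquad c_{\alpha0}=c_{0\alpha}=1.
\end{equation}
The fields $\partial_j$ and $S$ commute with $R_1$, while $\Omega$ rotates the Riesz transforms. Therefore
\begin{equation}\label{eq:comm}
 [Z^\alpha,R_1]=\frac1T\sum_{\beta<\alpha}MZ^\beta,\qquad
 Z^\alpha e^{\pm tR_1}=e^{\pm tR_1}\sum_{\beta\le\alpha,\ j\le\abs\alpha}(t/T)^jMZ^\beta ,
\end{equation}
where $\beta<\alpha$ means $\beta\le\alpha$ and $\beta\neq\alpha$.

A \emph{wave of order $k$} is a finite sum of terms $(t/T)^jMZ^\alpha\theta$ with $\abs\alpha\le k$. If $v$ is a wave of order $k$, then $\partial_jv$ and $Sv$ are waves of order $k+1$, and
\begin{equation}\label{eq:wave}
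 \cL_0v=T^{-1}v'+\sum M\cN(v'',v''')
\end{equation}
with waves $v',v'',v'''$ of order $k$.

Our bootstrap assumption is
\begin{equation}\label{eq:boot}
 \cD(f-f(0))\le\eps,\qquad\text{where}\quad\cD(g):=\sup_T\sum_{\abs\alpha\le n}\norm{Z^\alpha g}_{V(\cH)}.
\end{equation}
It implies $\cD(f)\lesssim\eps$. By \eqref{eq:comm}, \emph{every wave of order $n$ then satisfies Proposition \ref{prop:disp} with a factor $C\eps$}.

Both normal forms below are built from the polynomial
\[
 Q(y)=(1-y^2)(1-y^2/9),\qquad\text{for which}\quad1=y\Psi_k(y)+Q(y)^k
\]
with polynomials $\Psi_k$. Let $\Phi=X_0+X_1+X_2$. The polynomial $Q(\Phi)$ vanishes on $\{\pm1\}^3$, and $1-\Phi^2\equiv1-X_0^2$ modulo $X_1+X_2$. It therefore belongs to both of the ideals
\begin{equation}\label{eq:ideal}
 (1-X_0^2,\ 1-X_1^2,\ 1-X_2^2)\qquad\text{and}\qquad(1-X_0^2,\ X_1+X_2).
\end{equation}

\subsection{Convergence of the Profile}
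We first show that a polynomial bound on the energy is enough to improve \eqref{eq:boot}.

\begin{prop}\label{prop:profile}
Assume \eqref{eq:boot}, and suppose that $\norm{\theta(t)}_{N,T}\lesssim\eps T^{N/10^4}$ on every $I_T$. Then
\begin{equation}\label{eq:profile}
 \Var(f;\norm\cdot_{n+15,T})\lesssim\eps^2T^{-\frac12-\frac1{80}}\qquad\text{and}\qquad\cD(f-f(0))\lesssim\eps^2 .
\end{equation}
\end{prop}

\begin{proof}
The main point is that for waves $v_1,v_2$ of order $n-3$
\begin{equation}\label{eq:main}
 \norm{\cN(v_1,v_2)}_*\lessapprox\eps^2T^{-\frac12-\frac1{56}} .
\end{equation}

\emph{1. Null structure.} In this step $v_1,v_2$ may have order $n-1$. By Bernstein's inequality the frequencies of $v_1$ below $T^{-2}$ contribute $O(\eps^2T^{-2})$ to $\cN(v_1,v_2)$ in $L^\infty L^2$, and we discard them. Put
\[
 v_i^*=P_{\lambda_i,p_i}v_i,\qquad\cN_*=\cN(v_1^*,v_2^*),\qquad c_*=\eps^2\lambda_2^{1/2}\ip{\lambda_1}^{-1}\ip{\lambda_2}^{-1}.
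\]
The sum of $c_*$ over $p_1,p_2,\lambda_2$ and $\lambda_1\ge T^{-2}$ is $\lessapprox\eps^2$.

Each term of $\nabla^\perp\psi\cdot\nabla h$ contains a derivative $\partial_2$, and
\[
 \abs x^2\,\nabla^\perp\psi\cdot\nabla h=S\psi\,\Omega h-\Omega\psi\,Sh.
\]
These two facts give
\[
 \abs{\cN_*}\lesssim\lambda_2(p_1+p_2)\sum\abs{\tilde v_1}\abs{\tilde v_2},\qquad
 \abs x\abs{\cN_*}\lesssim\Big(1+\frac{\lambda_2}{\lambda_1}\Big)\sum\abs{\tilde v_1}\abs{\tilde v_2},
\]
where each $\tilde v_i$ is an admissible $(\lambda_i,p_i)$-localization of a wave of order $n$. We estimate one factor by \eqref{eq:b} and the other by \eqref{eq:a} or \eqref{eq:d}. For all $r>0$ this yields
\begin{align}
 \norm{\cN_*}_{\bar L^2L^2(\abs x\le r)}&\lesssim c_*T^{-3/2}r^{1/2},\label{eq:N1}\\
 \norm{\cN_*}_{\bar L^2L^2(\abs x\sim r)}&\lesssim c_*T^{-1}r^{-1/2},\label{eq:N2}\\
 \norm{\cN_*}_{\bar L^2L^2(\abs x\sim r)}&\lesssim c_*T^{-3/2}r^{-1/2}\min\Big(\frac1{p_1},\frac1{p_2}\sqrt{\frac{\lambda_2}{\lambda_1}}\Big).\label{eq:N3}
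\end{align}
These bounds hold with several powers of $\ip{\lambda_i}^{-1}$ to spare, which will absorb the factors $\lambda_1+\lambda_2$ below. Using \eqref{eq:N1} for $\abs x\le T^{1/2}$ and \eqref{eq:N2} elsewhere, we get
\begin{equation}\label{eq:N4}
 \norm{\cN_*}_{\bar L^2L^2}\lesssim c_*T^{-5/4}.
\end{equation}
After summation and the Leibniz rule, waves of order $n-3$ therefore satisfy
\begin{equation}\label{eq:N5}
 \norm{\cN(v_1,v_2)}_{\bar L^2H^2}\lessapprox\eps^2T^{-5/4}.
\end{equation}

Let $\kappa=1/14$. Denote by $\eta$ and $\zeta$ the frequencies of $v_1^*$ and $v_2^*$, and by $\xi=\eta+\zeta$ the output frequency. The next three steps cover all configurations.

\emph{2. The case $p_1\ge T^{-\kappa}$, and the case $p_2\ge T^{-\kappa}$, $\lambda_2\le8T^\kappa\lambda_1$.} The minimum in \eqref{eq:N3} is $O(T^{3\kappa/2})$. Split $\cN_*$ at $\abs x=T^{1/4}$, and apply the projection to $\abs\xi\lesssim\lambda_1+\lambda_2$ to both parts. For the outer part we use the first bound in \eqref{eq:dual1}. For the inner part we use the second, together with $\norm F_{L^1(\abs x\sim r)}\lesssim r\norm F_{L^2(\abs x\sim r)}$. This gives
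\[
 \norm{\cN_*}_*\lessapprox c_*T^{3\kappa/2}\big(T^{1-\frac32-\frac18}+T^{\frac34-\frac32+\frac18}\big)\lesssim c_*T^{-\frac12-\frac1{56}}.
\]

\emph{3. The case $p_1,p_2<T^{-\kappa}$, with the output restricted to $\abs{\xi_2}\ge T^{-\kappa/6}\abs\xi$.} We have $\abs{\xi_2}\le4(\lambda_1+\lambda_2)T^{-\kappa}$ on the output. The cutoff $m$ to these two conditions is $\nu$-transversal with $\nu=4(\lambda_1+\lambda_2)T^{-\kappa/2}$. By \eqref{eq:dual2} and \eqref{eq:N2}, each dyadic shell $\abs x\sim r\in[1,T^2]$ contributes to $\norm{m(D)\cN_*}_*$ at most
\[
 C(\nu rT)^{1/2}c_*T^{-1}r^{-1/2}\lesssim c_*T^{-\frac12-\frac1{56}}.
\]
The region $\abs x\le1$ contributes $O(c_*T^{-1})$ by \eqref{eq:dual2} and \eqref{eq:N1}. So does the region $\abs x\ge T^2$, by \eqref{eq:dual1} and \eqref{eq:N2}.

\emph{4. The nonresonant cases.} There remain
\begin{itemize}
\item[(a)] $p_1,p_2<T^{-\kappa}$, with the output restricted to $\abs{\xi_2}<T^{-\kappa/6}\abs\xi$;
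\item[(b)] $p_1<T^{-\kappa}\le p_2$ and $\lambda_2>8T^\kappa\lambda_1$.
\end{itemize}
Put $(X_0,X_1,X_2)=(\Lambda(\eta),\Lambda(\zeta),-\Lambda(\xi))$. In case (a) all $1-X_i^2$ are $O(T^{-\kappa/3})$. In case (b) both $1-X_0^2$ and $X_1+X_2$ are $O(T^{-\kappa})$. By \eqref{eq:ideal}, $\abs{Q(\Phi)}^{84}\lesssim T^{-2}$ in both cases.

For a polynomial $G$ let $\cN_G$ be $\cN$ with its symbol multiplied by $G(\Phi)$ and, in case (a), by the output cutoff. Up to that cutoff, $\cN_G$ is a finite sum of operators $M\cN(M'\cdot,M''\cdot)$. Young's inequality on the Fourier side gives
\[
 \norm{\cN_{Q^{84}}(v_1^*,v_2^*)}_{L^2}\lesssim T^{-2}\norm{\widehat{v_1^*}}_{L^1}\norm{\nabla v_2^*}_{L^2}\lesssim c_*T^{-2},
\]
which is acceptable. With $\Psi=\Psi_{84}$, the rest is $\cN_{y\Psi}(v_1^*,v_2^*)$, and
\begin{gather*}
 i\cN_{y\Psi}(v_1^*,v_2^*)=-\cL_0\cN_\Psi(v_1^*,v_2^*)+F,\\
 F=\cN_\Psi(\cL_0v_1^*,v_2^*)+\cN_\Psi(v_1^*,\cL_0v_2^*).
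\end{gather*}
We insert \eqref{eq:wave} into $F$. The terms with $T^{-1}v'$ are bounded by \eqref{eq:N4}. In the cubic terms we use \eqref{eq:N5} for the quadratic factor and \eqref{eq:a} for the other. Thus $\norm F_{\bar L^2L^2}\lessapprox c_*T^{-7/4}$, and $\norm F_*\lessapprox c_*T^{-3/4}$.

Finally let $H=e^{-tR_1}\cN_\Psi(v_1^*,v_2^*)$. On any interval, the square of the increment of $H$ is at most $C\int(\norm H_{L^2}^2+\norm{\partial_tH}_{L^2}^2)\,dt$ over that interval. By \eqref{eq:N4} and the identity above,
\[
 \Var(H;L^2)\lesssim\norm H_{L^2L^2}+\norm{\partial_tH}_{L^2L^2}\lessapprox c_*T^{-3/4}.
\]
This completes the proof of \eqref{eq:main}.

\emph{5. Interpolation.} We have $\partial_tf=-e^{-tR_1}\cN(\theta,\theta)$. By \eqref{eq:leib}, \eqref{eq:comm} and \eqref{eq:main},
\[
 \Var(f;\norm\cdot_{n-3,T})\lesssim\eps^2T^{-\frac12-\frac1{60}}.
\]
Placing the factor of lower order in $L^\infty$ gives $\norm{\partial_tf}_{N-1,T}\lesssim\eps T^{-1/2}\norm\theta_{N,T}$, and so
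\[
 \Var(f;\norm\cdot_{N-1,T})\lesssim\eps^2T^{\frac12+N/10^4}.
\]
We interpolate to the order $n+15$. The weight of the second bound is at most $36/N$, and $\frac{36}N(1.02+10^{-4}N)<\frac1{60}-\frac1{80}$. This proves the first claim.

For $\abs\alpha\le n$ and $T'\le T$ we have $\norm{Z^\alpha g}_\cH\lesssim(T')^s\norm g_{n+15,T'}$, where $Z^\alpha$ is formed with $T$. Apply this to the increments of $f$ on the intervals $I_{T'}$. Since $s<\frac12+\frac1{80}$, the sum over $T'$ converges, and the second claim follows.
\end{proof}

\subsection{Energy Estimates}
For functions on $I_T\times\R^2$ define
\[
 \norm w_Y=\norm w_{L^\infty L^2}+\Var(e^{-tR_1}w;H^{-2}).
\]
H\"older's inequality bounds the integral in the next lemma by $\eps T^{1/2}$. The lemma removes the factor $T^{1/2}$ without any logarithmic loss.

\begin{lemm}\label{lem:tri}
Assume \eqref{eq:boot} and let $a$ be a wave of order $n$. Let $w$ satisfy
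\[
 \norm w_Y+T^{1/2}\norm{\cL w}_{L^\infty L^2}\le1.
\]
Let $w'=\sum_i\mathbf 1_{J_i}w_i$, with finitely many disjoint intervals $J_i=[t_i,t_i')\subset I_T$, satisfy $\norm{w'}_Y\le1$ and
\[
 \sup_{J_i}\big(\norm{w_i}_{L^2}+T^{1/2}\norm{\cL w_i}_{L^2}\big)\le b_i,\qquad\sum b_i^2\le1.
\]
Then $\big|\int_{I_T}\int_{\R^2}aww'\,dx\,dt\big|\lesssim\eps$.
\end{lemm}

\begin{proof}
For a polynomial $G(X_0,X_1,X_2)$ define $\Gamma_G(a,w,w')$ by linearity, starting from the monomials:
\[
 \Gamma_{X_0^iX_1^jX_2^l}(a,w,w')=\int_{\R^2}\Lambda(D)^ia\;\Lambda(D)^jw\;\Lambda(D)^lw'\,dx .
\]
Set $\sigma=(1-2/q)/12$, fix an integer $k\ge2/\sigma$, and let $\Psi=\Psi_{3k}$.

\emph{1. Normal form.} We use \eqref{eq:wave}, noting that $\cN$ is a divergence and that $\norm{M\nabla F}_{L^\infty}\lesssim\norm F_{W^{2,\infty}}$. Together with \eqref{eq:e} this gives
\[
 \norm{Ma}_{L^\infty}\lesssim\eps T^{-1/2},\qquad\norm{\cL Ma}_{L^\infty}\lesssim\eps T^{-1}.
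\]
By \eqref{eq:cald}, $\norm{\cL Mw}_{L^2}\lesssim T^{-1/2}$ and $\norm{\cL Mw_i}_{L^2}\lesssim b_iT^{-1/2}$. Since $u$ is divergence free, we may differentiate $\Gamma$ using $\partial_t+u\cdot\nabla=-i\Lambda(D)+\cL$ on each factor. On $J_i$ we obtain
\[
 \int aww'\,dx=i\frac d{dt}\Gamma_{\Psi(\Phi)}(a,w,w')+\Gamma_{Q(\Phi)^{3k}}(a,w,w')+O(\eps/T).
\]
We use this identity on the intervals with $\abs{J_i}\ge1$. There are at most $T$ of them, so the boundary terms add up to at most $C\eps T^{-1/2}\sum b_i\lesssim\eps$. The shorter intervals contribute at most $C\eps T^{-1/2}\sum\abs{J_i}b_i\lesssim\eps$ directly. It remains to show that
\begin{equation}\label{eq:rem}
 \int_{I_T}\abs{\Gamma_{Q(\Phi)^{3k}}(a,w,w')}\,dt\lesssim\eps .
\end{equation}
For this we use only that $\norm w_Y,\norm{w'}_Y\le1$.

\emph{2. Factorization.} By \eqref{eq:ideal} there are polynomials $G_0,G_1,G_2$ with
\[
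 Q(\Phi)^{3k}=(1-X_0^2)G_0+(X_1+X_2)^k\big[(1-X_1^2)^kG_1+(1-X_2^2)^kG_2\big].
\]
Since $1-\Lambda(D)^2=-R_2^2$, the first term is controlled by the bound for $R_2^2Ma$ in \eqref{eq:e}. The other two are symmetric, and the monomials of $G_1$ can be absorbed into $a,w,w'$. So it suffices to prove, with $a_*=P_{\lambda,p}a$, the summable bound
\begin{equation}\label{eq:piece}
 \int_{I_T}\abs{\Gamma_{(X_1+X_2)^k}(a_*,R_2^{2k}w,w')}\,dt\lesssim\eps\min(\lambda^{1/q},\lambda^{-1})\,p^{\sigma/5}.
\end{equation}
By \eqref{eq:c} and \eqref{eq:d}, for each $M$ there is a function $h$ such that
\begin{equation}\label{eq:astar}
 \abs{Ma_*(t,x)}\le\eps c_\lambda\frac\lambda{Tp}\,h(t)\,\ip{x_1/L}^{-1},\qquad L=\frac{Tp^2}\lambda,\quad\norm h_{\bar L^q}\lesssim1 .
\end{equation}

\emph{3. Four frequency regions.} Let $\eta,\xi,\xi'$ be the frequencies of $a_*,w,w'$, so that $\eta+\xi+\xi'=0$. Put $\mu_\pm=100\ip\lambda p^{\mp\sigma}$. We split $w$ by sharp cutoffs into the following regions, each taken outside the previous ones.

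(i) $\abs\xi\ge\mu_+$. Here $X_1+X_2=\Lambda(\xi)-\Lambda(\xi+\eta)$. On $\abs\xi\sim\mu\ge\mu_+$ and $\abs\eta\sim\lambda$, its $k$-th power has derivatives $\partial_\xi^i\partial_\eta^j$ of size $O((\lambda/\mu)^k\mu^{-\abs i}\lambda^{-\abs j})$. After smooth localization its inverse Fourier transform thus has $L^1$ norm $O((\lambda/\mu)^k)$. Summing over dyadic $\mu$, the contribution to \eqref{eq:piece} is at most
\[
 Cp^{\sigma k}\norm{a_*}_{L^1L^\infty}\lesssim\eps c_\lambda\lambda p.
\]
In the other regions we expand $(X_1+X_2)^k$ into monomials.

(ii) $\abs{\xi_2}\le p^\sigma\abs\xi$. The factor $R_2^{2k}$ gains $p^{2\sigma k}$, and we get the same bound.

(iii) $\abs\xi\le\mu_-$. On this set $R_2^{2k}$ is $\mu_-$-transversal, and the profile of $w$ has norm $O(\ip\lambda^2)$ in $V(L^2)$. We use \eqref{eq:astar}, the bound \eqref{eq:ls} for $w$ with $\tilde q=2+\sigma/2$, and the $L^\infty L^2$ bound for $w'$. The contribution is at most
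\[
 C\eps c_\lambda\frac\lambda p\ip\lambda^2\Big(\frac{\mu_-p^2}\lambda\Big)^{1/\tilde q}\lesssim\eps c_\lambda\ip\lambda^3\lambda^{1-1/\tilde q}p^{\sigma/5}.
\]

(iv) In the remaining region $\abs\xi\le\mu_+$ and $\abs{\xi_2}\ge100\ip\lambda p^{2\sigma}$. Since $\abs{\eta_2}\le4\lambda p$, we may also restrict $w'$ to $\abs{\xi'}\le2\mu_+$ and $\abs{\xi_2'}\ge\ip\lambda p^{2\sigma}$. Both cutoffs are $\nu$-transversal with $\nu\sim\ip\lambda p^{-7\sigma}$, and both localized profiles have norm $O(\mu_+^2)$ in $V(L^2)$. We share the weight in \eqref{eq:astar} between $w$ and $w'$, and apply \eqref{eq:ls} to each with $2/\tilde q=1-1/q$. The contribution is at most
\[
 C\eps c_\lambda\frac\lambda p\,\mu_+^4\Big(\frac{\nu p^2}\lambda\Big)^{1-1/q}\lesssim\eps c_\lambda\ip\lambda^5\lambda^{1/q}p^{1-2/q-11\sigma}=\eps c_\lambda\ip\lambda^5\lambda^{1/q}p^\sigma .
\]
This proves \eqref{eq:piece}, and hence \eqref{eq:rem}.
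\end{proof}

We use the weighted energy
\begin{equation}\label{eq:energy}
 \cE^2=\sum_{\abs\alpha\le N}\varkappa^{2[\alpha]}\norm{Z^\alpha\theta}_{L^2}^2,\qquad[\alpha]=2\abs\alpha-\alpha_2,
\end{equation}
with a small parameter $\varkappa>0$. Note that $\beta<\alpha$ implies $[\beta]\le[\alpha]-1$. The special role of $\alpha_2$ will matter only in Section \ref{sec:bouss}.

\begin{prop}\label{prop:energy}
Let $\delta>0$ and assume \eqref{eq:boot}, with $\eps$ small in terms of $N$ and $\delta$. Then $\norm{\theta(t)}_{N,T}\lesssim_\delta\eps T^\delta$ on every $I_T$.
\end{prop}

\begin{proof}
Let $E=\sup_{I_T}\norm\theta_{N,T}$ and $E'=\sum_{\abs\alpha\le N}\norm{Z^\alpha\theta}_Y$. By \eqref{eq:leib} and \eqref{eq:comm}, for $\abs\alpha\le N$
\begin{equation}\label{eq:Za}
 \cL Z^\alpha\theta=\sum aw+\frac1T\sum_{\beta<\alpha}MZ^\beta\theta .
\end{equation}
Here each $a$ is a wave of order $n$, and each $w$ has the form $MZ^\beta\theta$ with $\abs\beta\le N$. Indeed, the only term of \eqref{eq:leib} with $\gamma=\alpha$ is part of $\cL$, and in the others we take $a$ to be the factor of lower order. It follows from \eqref{eq:Za}, \eqref{eq:e} and \eqref{eq:cald} that all such $w$ satisfy $\norm{\cL w}_{L^2}\lesssim T^{-1/2}E$.

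We first bound $E'$ by duality. Take a partition of $I_T$ into intervals $J_i$, and functions $g_i$ with $\sum\norm{g_i}_{H^2}^2\le1$. Let $w'=\sum\mathbf 1_{J_i}e^{tR_1}g_i$. On $J_i$ we have $\cL w'=u\cdot\nabla w'$, and likewise for $\nabla w'$. So $w'$ and $\nabla w'$ satisfy the hypotheses of Lemma \ref{lem:tri} up to a constant. The sum of the increments of $e^{-tR_1}Z^\alpha\theta$ paired with the $g_i$ equals
\[
 \iint\cL_0Z^\alpha\theta\;w'=\iint Z^\alpha\theta\;u\cdot\nabla w'+\sum\iint aww'+O(E).
\]
By Lemma \ref{lem:tri} this is $O(\eps E'+E)$. Hence $E'\lesssim E+\eps E'$, that is, $E'\lesssim E$.

Next multiply \eqref{eq:Za} by $\varkappa^{2[\alpha]}Z^\alpha\theta$ and integrate over $[T-1,t)\times\R^2$. The operators $R_1$ and $u\cdot\nabla$ are skew-adjoint. Lemma \ref{lem:tri} applies with the single interval $[T-1,t)$ and $w_1=Z^\alpha\theta$. We obtain
\[
 \cE(t)^2\le\cE(T-1)^2+(C\varkappa+C_\varkappa\eps)\sup_{I_T}\cE^2 .
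\]
Choosing first $\varkappa$ and then $\eps$ small gives $\sup_{I_T}\cE\le2^\delta\cE(T-1)$. Replacing $T$ by $2T$ does not increase $\cE$, so the claim follows by iteration.
\end{proof}

\subsection{Global Existence and Scattering}
We can now prove our first main result.

\begin{thm}\label{thm:sqg}
Let $N\ge10^5$, $n=\lfloor N/2\rfloor+1$ and $0<\delta<1$. There is $\eps_0>0$ such that if $\norm{\theta_0}_{X^N}\le\eps\le\eps_0$, then \eqref{eq:sqg} has a unique global solution $\theta\in C([0,\infty);H^N)$ with $\theta(0)=\theta_0$. It satisfies
\[
 \norm{\theta(t)}_{H^N}\lesssim\eps(1+t)^\delta,\qquad
 \norm{\theta(t)}_{H^n}\lesssim\eps,\qquad
 \norm{(\theta,u)(t)}_{W^{n,\infty}}\lesssim\eps(1+t)^{-1/2}.
\]
Moreover, there is $\theta_\infty\in H^n$ such that
\[
 \norm{\theta(t)-e^{tR_1}\theta_\infty}_{H^n}\lesssim\eps^2(1+t)^{-1/2}.
\]
\end{thm}

\begin{proof}
The quantity $\cD(f-f(0))$, computed on $[0,t]$, vanishes at $t=0$ and is continuous in $t$. (When $t$ enters a new interval $I_T$, the new term in the supremum starts no larger than the previous one.) As long as it is at most $\eps$, Propositions \ref{prop:energy} and \ref{prop:profile} show that it is at most $C\eps^2\le\eps/2$. Thus \eqref{eq:boot} holds on the whole interval of existence. By Proposition \ref{prop:energy} the $H^N$ norm cannot blow up, so the solution is global. The decay follows from \eqref{eq:e}. The $H^n$ bound and the scattering statement follow by summing \eqref{eq:profile} over $T$.
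\end{proof}

\begin{rema}
The hypothesis holds if $\ip x^N\theta_0$ is small in $H^N$. We have not tried to lower $N$. The hypothesis is stronger than the condition $H^{4+}\cap W^{3+,1}$ of \cite{EW}, and it asks for more angular regularity than \cite{JW}. We make no claim about global existence in those larger classes.
\end{rema}

\section{The Sharp Stability Time for the Inviscid Boussinesq System}\label{sec:bouss}

\subsection{Diagonalized Equations}
Put $b=\abs\nabla^{-1}\omega$, so that $u=\nabla^\perp\abs\nabla^{-1}b$, and let $U_\pm=b\mp\rho$. The $X^k$ norms of $U=(U_+,U_-)$ and of $(u,\rho)$ are equivalent.

We have $\abs\nabla=\sum\partial_jR_j$ and $\cN(\partial_jb,R_jb)=0$. It follows that $\abs\nabla^{-1}(u\cdot\nabla\omega)=-\sum R_j\cN(b,R_jb)$, and \eqref{eq:bouss} becomes
\begin{equation}\label{eq:diag}
 (\partial_t\mp R_1)U_\pm=-\cN(b,U_\pm)-\cC(b,b),
\end{equation}
where
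\[
 \cC(g,h)=-\sum_jR_j\cN(g,R_jh)-\cN(g,h)=-\sum_jR_j\big[\nabla^\perp\abs\nabla^{-1}g\cdot\nabla,R_j\big]h .
\]
The symbol of $\cC$ is that of $\cN$ multiplied by
\begin{equation}\label{eq:Csym}
 \frac{(\eta+\zeta)\cdot\zeta}{\abs{\eta+\zeta}\abs\zeta}-1 .
\end{equation}
In particular $\cC$ also satisfies \eqref{eq:leib}. We let $f=(e^{-tR_1}U_+,e^{tR_1}U_-)$, and we define waves of sign $\pm$ from $U_\pm$ as in Section \ref{sec:sqg}.

\subsection{Long-Time Existence}
We will need the lifespan to improve with the regularity of the data.

\begin{prop}\label{prop:life}
There is an absolute constant $c_0>0$ with the following property. Let $N\ge10^5$ and $K\ge1$. Suppose that
\[
 \norm{(u_0,\rho_0)}_{X^{15}}\le\eps,\qquad\norm{(u_0,\rho_0)}_{X^N}\le K\eps,\qquad\eps\le\eps_0(N,K).
\]
Then the solution of \eqref{eq:bouss} exists in $H^N$ for $1+t\le(c_0N\abs{\log\eps}/\eps)^2$, and on this interval $\cD(f-f(0))\lesssim_{N,K}\eps^2$.
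\end{prop}

\begin{proof}
We again assume \eqref{eq:boot} and improve it. Constants may depend on $N$ and $K$, except for $C_0$ and $C_1$, which are absolute.

\emph{1. Proposition \ref{prop:profile} holds for \eqref{eq:diag}.} The nonlinearity is a sum of terms $M\cN(v_1,v_2)$. Steps 1, 2, 3 and 5 of the proof do not depend on the signs of the waves. In Step 4 the $X_i$ acquire the signs of the two inputs and of the output, which does not affect case (a). Case (b) requires that $v_2$ and the output have the same sign. This is true for the terms coming from $\cN(b,U_\pm)$.

It remains to treat $\cC(v_1^*,v_2^*)$ in case (b), where $\abs\eta/\abs\zeta\le T^{-\kappa}/2$. The factor \eqref{eq:Csym} vanishes at $\eta=0$. Its Taylor expansion is
\[
 \sum_{1\le\abs\beta<28}\eta^\beta\abs\zeta^{-\abs\beta}m_\beta(\zeta/\abs\zeta)+O(T^{-2})
\]
with smooth functions $m_\beta$. The remainder is handled by Young's inequality, as in Step 4. Every other term gives $(\lambda_1/\lambda_2)^{\abs\beta}\cN_*$, formed with admissible multipliers. This prefactor cancels $\sqrt{\lambda_2/\lambda_1}$ in \eqref{eq:N3}. Since $p_2\ge T^{-\kappa}$, Step 2 applies.

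\emph{2. Energy.} Define $\cE$ by \eqref{eq:energy} with $U$ in place of $\theta$. We claim that on $I_T$
\begin{equation}\label{eq:Eb}
 \frac d{dt}\cE\le\Big[C_0\eps T^{-1/2}+C\varkappa\big(\eps T^{-1/2}+T^{-1}\big)+C_\varkappa h(t)\Big]\cE,
\end{equation}
where $h$ is a finite sum of norms $\norm{R_2v}_{L^\infty}$ of waves of order $n$. Apply $Z^\alpha$ to \eqref{eq:diag} and expand by \eqref{eq:leib}. The transport term is skew-adjoint, and the commutator with $R_1$ contributes $C\varkappa/T$. We consider the other terms in three groups.

The terms $\cN(Z^\alpha b,U_\pm)$, $\cC(Z^\alpha b,b)$ and $\cC(b,Z^\alpha b)$ have coefficient one. By \eqref{eq:cald} and \eqref{eq:e}, their $L^2$ norms are at most an absolute constant times $T^{-1/2}\norm f_{V(\cH)}\norm{Z^\alpha U}_{L^2}$. By \eqref{eq:boot} and the $X^{15}$ bound, $\norm f_{V(\cH)}$ is at most an absolute constant times $\eps$. This gives the first term of \eqref{eq:Eb}.

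Next consider the remaining $\cC$ terms, and the remaining terms $\cN(Z^\beta b,Z^\gamma U_\pm)$ with $\abs\beta>\abs\gamma$. We put the factor of lower order in $L^\infty$, using \eqref{eq:cald} for $\cC$ when $\abs\beta\le\abs\gamma$. The factor in $L^2$ has an index $<\alpha$, so the weights gain a factor $\varkappa$.

Finally, for $\abs\beta\le\abs\gamma$ and $\gamma\ne\alpha$ we have
\[
 \cN(Z^\beta b,Z^\gamma U_\pm)=R_2Z^\beta b\;\partial_1Z^\gamma U_\pm-R_1Z^\beta b\;\partial_2Z^\gamma U_\pm .
\]
The first product is controlled by $h$. So is the second if $\beta_2\ge1$, because $R_1\partial_2=R_2\partial_1$. If $\beta_2=0$, then $\gamma_2=\alpha_2$ and $\abs\gamma<\abs\alpha$. Hence $[\gamma+e_2]\le[\alpha]-1$, and we again gain a factor $\varkappa$. This proves \eqref{eq:Eb}.

\emph{3. Conclusion.} Fix $\varkappa$ with $C\varkappa\le1$. By \eqref{eq:e}, $\int_0^th\lessapprox\eps$, which is small on our time interval. Thus
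\[
 \norm{U(t)}_{N,T}\lesssim\eps T^2e^{C_1\eps\sqrt T}.
\]
If $T\le\eps^{-2}$, the exponential is bounded. Otherwise $C_1\eps\sqrt T\le C_1c_0N\abs{\log\eps}\le C_1c_0N\log T$. For a small absolute $c_0$ we get $\norm{U(t)}_{N,T}\lesssim\eps T^{N/10^4}$ in both cases. Step 1 now gives $\cD(f-f(0))\lesssim\eps^2$, and we conclude by continuity.
\end{proof}

\subsection{Nonlinear Instability}
Our second main result gives matching upper and lower bounds for the growth of perturbations.

\begin{thm}\label{thm:bouss}
Let $N\ge10^5$. There are $c,C>0$, depending only on $N$, such that the following holds.
\begin{itemize}
\item[(i)] If $\norm{(u_0,\rho_0)}_{X^N}\le\eps\le\eps_0(N)$, then \eqref{eq:bouss} has a unique solution $(u,\rho)$, continuous with values in $H^N$, for $0\le t\le c\,\eps^{-2}\abs{\log\eps}^2$. It satisfies
\[
 \norm{(u,\rho)(t)}_{H^N}\le C\eps e^{C\eps\sqrt t},\qquad\norm{(u,\rho)(t)}_{W^{1,\infty}}\le C\eps(1+t)^{-1/2}.
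\]
\item[(ii)] Let $K\ge1$, $\eps\le\eps_0(N,K)$ and $\eps^{-2}\le t_*\le K\eps^{-2}\abs{\log\eps}^2$. Then there are Schwartz data with $\norm{(u_0,\rho_0)}_{X^N}\le\eps$ whose solution is smooth on $[0,t_*]$ and satisfies
\[
 \sup_{t\le t_*}\norm{(u,\rho)(t)}_{H^N}\ge c\,\eps e^{c\eps\sqrt{t_*}}.
\]
\end{itemize}
\end{thm}

\begin{rema}
By (i), all these solutions remain $O(\eps^{1/2})$ in $H^N$ up to a small multiple of $\eps^{-2}\abs{\log\eps}^2$. By (ii) with $K$ large, some of them exceed size one by a large multiple of this time. The theorem does not decide whether solutions eventually become singular.
\end{rema}

\begin{proof}
Part (i) follows from Proposition \ref{prop:life}, the decay \eqref{eq:e} and the usual $H^N$ energy inequality. We prove (ii). Let $T$ be the largest dyadic number with $2T\le1+t_*$. The notation $o(1)$ refers to $\eps\to0$ with $N$ and $K$ fixed.

\emph{1. The driving solution.} Let $(\bar u,\bar\rho)$ have the data $\bar u_0=0$ and $\bar\rho_0=c_1\eps x_1e^{-\abs x^2}$, where $c_1=c_1(N)>0$ makes the $X^N$ norm at most $\eps/2$. Apply Proposition \ref{prop:life} with a regularity index that is large in terms of $K$. The solution is then smooth on $[0,t_*]$, and its profile differs from that of the linear solution by $O(\eps^2)$ in $V(\cH)$. By uniqueness it is odd in $x$, so $\bar u(t,0)=0$.

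The linear solution is given by $\hat\rho=\cos(t\Lambda)\widehat{\bar\rho_0}$ and $\hat b=i\sin(t\Lambda)\widehat{\bar\rho_0}$. In polar coordinates one finds, with the Bessel functions $J_0$ and $J_1$,
\[
 \partial_1\rho^{\rm lin}(t,0)=-2c_1\eps J_0''(t),\qquad
 \partial_2u_1^{\rm lin}(t,0)=\mathrm{const}\cdot\eps\,\frac d{dt}\frac{J_1(t)}t .
\]
Write $\rho_j(t)=\partial_j\bar\rho(t,0)$ and $\tau=t-\pi/4$. Note that $\partial_2\bar\rho$ contains a factor $R_2$, and that $\partial_2\bar u_1=-\abs\nabla R_2^2\bar b$. The Bessel asymptotics and \eqref{eq:e} therefore give, on $I_T$,
\begin{equation}\label{eq:origin}
\begin{gathered}
 \rho_1=2c_1\eps\sqrt{2/(\pi t)}\,\cos\tau+O(\eps T^{-3/2}+\eps^2T^{-1/2}),\\
 \abs{\rho_2}\lesssim\eps T^{-1/2},\qquad\norm{\rho_2}_{L^1(I_T)}+\norm{\partial_2\bar u_1(\cdot,0)}_{L^1(I_T)}\lessapprox\eps,\\
 \Big|\int_{T-1}^t\partial_2\bar u_1(t',0)\,dt'\Big|\lesssim\eps T^{-3/2}+\eps^2T^{-1/500}.
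\end{gathered}
\end{equation}

\emph{2. The amplitude equations.} Let $D_t=\partial_t+\bar u\cdot\nabla$, and let $\phi$ solve $D_t\phi=0$ with linear initial data. The quantity $G=-\nabla^\perp\phi\cdot\nabla(\bar\rho-x_2)$ is the Jacobian of two transported functions, so $D_tG=0$. A perturbation with $\omega\approx\lambda Ae^{i\lambda\phi}$ and $\rho\approx Be^{i\lambda\phi}$ solves the linearized system to leading order in $\lambda$ if
\begin{equation}\label{eq:amp}
 D_tA=i\,\partial_1\phi\,B,\qquad D_tB=i\,G\abs{\nabla\phi}^{-2}A .
\end{equation}
We study this system at the stagnation point $x=0$. There $\xi(t)=\nabla\phi(t,0)$ satisfies $\dot\xi_k=-\partial_k\bar u\cdot\xi$, and $G=\xi_1(1-\rho_2)+\xi_2\rho_1$ is constant. Also $\dot\rho_2=(1-\rho_2)\partial_2\bar u_2-\rho_1\partial_2\bar u_1$. With $z=\xi_2/(1-\rho_2)$ we obtain
\[
 \xi=\Big(\frac G{1-\rho_2}-z\rho_1,\ z(1-\rho_2)\Big),\qquad\dot z=-\frac{G\,\partial_2\bar u_1}{(1-\rho_2)^2}.
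\]
Choose $\xi(0)$ so that $G=1/2$ and $z(T-1)=\sqrt3/2$. By \eqref{eq:e}, $\abs{\xi(t)}=1+o(1)$ on $[0,2T-1]$. By \eqref{eq:origin}, $\abs{z-\sqrt3/2}\lessapprox\eps^2T^{-1/500}$ on $I_T$.

Since $T\le K\eps^{-2}\abs{\log\eps}^2$, the following identities hold up to errors that are $o(1)$ in $L^1(I_T)$:
\[
 \xi_1=\tfrac12(1+e),\qquad G\abs\xi^{-2}=\tfrac12(1-\tfrac12e),\qquad e=-a(t)\cos\tau,\quad a(t)=c_2\eps t^{-1/2}.
\]
Here $c_2>0$ depends only on $N$.

\emph{3. Parametric resonance.} Put $y_\pm=e^{\mp i\tau/2}(A\pm B)$. Up to such errors in the coefficients, \eqref{eq:amp} at $x=0$ reads
\[
 \dot y=\frac{ie(t)}8\begin{pmatrix}1&-3\exp(-i\tau)\\3\exp(i\tau)&-1\end{pmatrix}y=a(t)\big(H+H_1'(\tau)\big)y,
 \qquad H=\frac3{16}\begin{pmatrix}0&i\\-i&0\end{pmatrix},
\]
where $H_1$ is a matrix of trigonometric polynomials. The substitution $y=(1+aH_1)\tilde y$ gives $\dot{\tilde y}=(aH+\mathcal R)\tilde y$ with $\norm{\mathcal R}_{L^1(I_T)}=o(1)$, because $\int_{I_T}(a^2+\abs{\dot a})=o(1)$.

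The matrix $H$ is Hermitian with eigenvalues $\pm3/16$. By Duhamel's formula and Gr\"onwall's lemma, the propagator for $\tilde y$ across $I_T$ differs from $\exp(H\int a)$ by $o(1)\exp(\frac3{16}\int a)$. So the propagator $\Pi$ of \eqref{eq:amp} at $x=0$ satisfies
\[
 \norm{\Pi(2T-1,T-1)}\gtrsim e^{2c_3\eps\sqrt T},\qquad c_3=c_3(N)>0.
\]
The system is $2\times2$ and trace free, so $\norm{\Pi^{-1}}=\norm\Pi$. Hence $\norm{\Pi(t_1,0)}\gtrsim e^{c_3\eps\sqrt T}$ for $t_1=T-1$ or for $t_1=2T-1$.

\emph{4. A nonlinear solution.} Now fix $\eps$. Solve \eqref{eq:amp} with data equal to a maximizing unit vector for $\Pi(t_1,0)$, multiplied by an $L^2$-normalized bump function supported near the origin. The flow of $\bar u$ preserves area. If the support is small enough, then $\frac12\le\abs{\nabla\phi}\le2$ on the support of $(A,B)$ for $t\le t_1$, and
\[
 \norm{(A,B)(t_1)}_{L^2}\gtrsim e^{c_3\eps\sqrt T}.
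\]
Define a perturbation of velocity and density by
\[
 W_\lambda=\operatorname{Re}\Big(\lambda^{-1}\nabla^\perp\big(A\abs{\nabla\phi}^{-2}e^{i\lambda\phi}\big),\ Be^{i\lambda\phi}\Big).
\]
Insert $W_\lambda$ into the system linearized at $(\bar u,\bar\rho)$. By \eqref{eq:amp}, the error in the density equation is $O(\lambda^{-1})$ in $L^2$. The error in the vorticity equation has mean zero and has the form $\operatorname{Re}(r_\lambda e^{i\lambda\phi})$, with $r_\lambda$ bounded in $C_c^\infty$. It is therefore $O(\lambda^{-1})$ in $\dot H^{-1}$.

For large $\lambda$ we have $\norm{W_\lambda(0)}_{X^N}\lesssim_N\lambda^N$. So for a suitable $c_4=c_4(N)>0$ the function
\[
 (u^a,\rho^a)=(\bar u,\bar\rho)+c_4\eps\lambda^{-N}W_\lambda
\]
has Schwartz initial data of size at most $\eps$ in $X^N$. Let $(u,\rho)$ be the exact solution with these data. The data converge to those of $(\bar u,\bar\rho)$ in $H^{N-1}$ as $\lambda\to\infty$. Hence $(u,\rho)$ is smooth on $[0,t_*]$ for large $\lambda$.

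On $[0,t_1]$ the function $(u^a,\rho^a)$ is Lipschitz uniformly in $\lambda$, and it solves the velocity form of \eqref{eq:bouss} up to $O(\lambda^{-N-1})$ in $L^2$. The $L^2$ energy estimate for the difference gives
\[
 \norm{(u,\rho)(t_1)-(u^a,\rho^a)(t_1)}_{L^2}=O(\lambda^{-N-1}).
\]
By nonstationary phase, the part of $W_\lambda(t_1)$ with frequencies below $\lambda/4$ tends to zero in $L^2$. The part of $(\bar u,\bar\rho)(t_1)$ with frequencies above $\lambda/4$ is $o(\lambda^{-N})$ in $L^2$. Projecting to frequencies above $\lambda/4$, we conclude that
\[
 \liminf_{\lambda\to\infty}\norm{(u,\rho)(t_1)}_{H^N}\gtrsim4^{-N}c_4\eps\norm{(A,B)(t_1)}_{L^2}\gtrsim_N\eps e^{c_3\eps\sqrt T}.
\]
Since $T\sim t_*$, this proves (ii).
\end{proof}

\end{document}
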